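\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ep}{\epsilon}
\newcommand{\pt}{\partial_\tau}
\newcommand{\ko}{\mathring{\kappa}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Sc}{\mathcal{S}}
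\newcommand{\cs}{\mathsf{c}}
\newcommand{\Gs}{\mathsf{G}}

\begin{document}

\title[Big Bang Singularities with Tilted Fluids]{The Stability of Big Bang Singularities with Tilted Relativistic Fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Einstein--Euler--scalar field equations with equation of state $p=K\rho$ in the direction of the big bang, without symmetry assumptions. We first prove that the big bang of the FLRW solutions is nonlinearly stable for every $K\in(0,1)$. In three space dimensions this was known only for $K>1/3$, which excludes radiation. The proof uses a transformation of the fluid variables that makes the symmetriser block diagonal at all velocities. A lower order correction of the energy compensates for its degeneration at the speed of light. The argument covers all subcritical Kasner exponents below $1/(2-K)$, and in ten or more space dimensions it needs no scalar field. We then show, again in three dimensions, that arbitrarily small perturbations of the flat FLRW solution can drive the fluid to the speed of light exactly when $K\leq 1/3$, and that density spikes form when $K<1/3$. Thus the tilt instability occurs, but it does not destroy the quiescent singularity.
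\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Einstein--Euler--scalar field system}
The subject of this paper is the system
\begin{subequations}\label{EES}
\begin{align}
\Ric[g]-\tfrac12 R[g]\,g&=d\phi\otimes d\phi-\tfrac12 g(\nabla\phi,\nabla\phi)\,g+T,\\
\Box_g\phi&=0,\qquad \Div_g T=0,\\
T&=(\rho+p)\,u^\flat\otimes u^\flat+p\,g
\end{align}
\end{subequations}
on a spacetime of dimension $1+d$, $d\geq2$, with closed Cauchy hypersurface $\Sigma$. The fluid has energy density $\rho>0$, unit timelike velocity $u$ and pressure
\begin{equation*}
p=K\rho,\qquad 0<K<1 .
\end{equation*}
The value $K=1/d$ describes radiation, the standard model for the hot matter of the early Universe. For constant $\phi$, \eqref{EES} is the Einstein--Euler system.

In the presence of a scalar field the big bang is expected to be \emph{quiescent}. This means that near each spatial point the metric approaches a Kasner metric
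\begin{equation*}
-d\bar t^{\,2}+\sum_{I=1}^d\bar t^{\,2q_I}(dx^I)^2,\qquad \sum_I q_I=1,\qquad \sum_I q_I^2\leq1,
\end{equation*}
as $\bar t\searrow0$, and that the fluid has no influence on this limit. Equality in the last relation is the case without scalar field. The FLRW solutions have $q_I=1/d$.

\subsection{Earlier work}
Without a fluid, the stability of the FLRW big bang was proved by Rodnianski and Speck \cite{RS18}, who also treated the stiff fluid $K=1$. Fournodavlos, Rodnianski and Speck \cite{FRS} extended the scalar field result to all \emph{subcritical} exponents,
\begin{equation}\label{subcrit}
q_I+q_J-q_B<1\qquad\text{for all }I\neq J\text{ and all }B .
\end{equation}
A criterion that refers to no background solution was found in \cite{OGPR}. Spatially localised results were obtained in \cite{BO21,BOZ,FG,Zh}.

\subsubsection{Fluids near a quiescent singularity}
Let $v$ be the velocity of the fluid relative to the Kasner observers, called the \emph{tilt}, and let $\Gamma=(1-|v|^2)^{-1/2}$. If spatial derivatives are dropped from the Euler equations, one finds \cite{BL17,SU}
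\begin{equation}\label{formal}
\Gamma^{1-K}v_I\approx V_I(x)\,\bar t^{\,K-q_I}.
\end{equation}
The tilt therefore decays if $K>\max q_I$. In this regime Beyer and Oliynyk proved stability for a test fluid on a Kasner background \cite{BO20}. For the coupled system \eqref{EES} they proved that the flat FLRW big bang is stable when $1/d<K<1$ \cite{BO23}, and they left the range $K\leq1/d$ as an open problem.

In that range \eqref{formal} predicts that the fluid can reach the speed of light at some points while staying at rest at others. Beyer, Marshall and Oliynyk \cite{BMO} observed this numerically for $d=3$ and $K<1/3$ in Gowdy symmetry, together with spikes in the density. They could not decide whether radiation is unstable. Recently Beyer \cite{B26} constructed test fluids on prescribed, asymptotically Kasner spacetimes that approach the speed of light at every point. Analogous effects in exponentially expanding spacetimes are studied in \cite{FMO,Ol}. To our knowledge, no big bang stability theorem for \eqref{EES} was available for any $K\leq 1/d$.

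\textit{Notation:} The indices $I,J,B,Q$ refer to an orthonormal spatial frame and $i$ to spatial coordinates. They run from $1$ to $d$ and are summed when repeated. The symbol $\partial$ denotes spatial coordinate derivatives. We write $F*G$ for a bilinear expression with constant coefficients.

\subsection{Results and methods of this paper}
We say that a solution has a \emph{stable big bang} if the following holds for all smooth initial data that are close enough to its own in a Sobolev norm of sufficiently high order. In the contracting direction the maximal development ends in a quiescent singularity with curvature blow-up, at which the fluid is negligible. The precise conclusions are those of Theorem \ref{thm:main}, which hold beyond a suitable Cauchy hypersurface.

\begin{thm}\label{thm:FLRW}
Let $d\geq2$ and $0<K<1$. Every FLRW solution of \eqref{EES} with closed spatial slices and non-constant $\phi$ has a stable big bang.
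\end{thm}

The spatial curvature may have either sign or vanish. The second result concerns anisotropic backgrounds.

\begin{thm}\label{thm:Kasner}
Let $0<K<1$. Every non-tilted Bianchi~I solution of \eqref{EES} on $\mathbb T^d$ whose limiting Kasner exponents satisfy \eqref{subcrit} and
\begin{equation}\label{fluidcond}
\max_I q_I<\frac1{2-K}
\end{equation}
has a stable big bang. If $\phi\equiv0$, this refers to perturbations with $\phi\equiv0$. Such solutions of the Einstein--Euler equations exist for all $d\geq10$ and all $K\in(0,1)$.
\end{thm}

Both theorems follow from a criterion, Theorem \ref{thm:main}, which involves no background solution and no smallness of the tilt or the vorticity. The third result describes the fluid. Here the tilt is measured relative to the level sets of $\phi$, and limits are taken along their normal curves.

\begin{thm}\label{thm:tilt}
Consider sufficiently small perturbations of a solution as in Theorem \ref{thm:FLRW}.
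\begin{enumerate}[(a)]
\item If $K>1/d$, then $v\to0$ uniformly.
\item If $K<1/d$ and the vorticity is non-zero on a dense set, then $\Gamma\to\infty$ on an open dense subset of $\Sigma$.
\item If $K\leq1/d$ and the background is the standard flat torus, there are arbitrarily small perturbations for which $\Gamma\to\infty$ at some points and $\Gamma\equiv1$ at others. For $K<1/d$ their fractional density gradient $\partial\rho/\rho$ blows up.
\end{enumerate}
\end{thm}

On the flat torus, part (a) is contained in \cite{BO23}. Part (c) shows that radiation lies on the unstable side.

\subsubsection{The change of fluid variables}
Our change of variables resembles that of Fajman, Ofner, Oliynyk and Wyatt \cite{FOOW}, who studied small velocities in linearly expanding spacetimes. They multiply the velocity by a function of the density and modify the density by a function of the speed. These functions are chosen to remove, at first order in the velocity, the entries of the coefficient matrices that obstruct a Fuchsian energy estimate.

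We need an exact cancellation, because our velocities are not small. With $n$ the lapse, we use
\begin{equation*}
m=n\rho^{\frac K{1+K}},\qquad z_I=m\,u_I,\qquad \mu=m\,(1+|z|^2/m^2)^{K/2}.
\end{equation*}
In the variables $(m,z)$ the off-diagonal blocks of the symmetriser vanish identically, and all coefficients are smooth up to $|v|=1$. In the variables $(\mu,z)$ the terms that survive at the singularity are linear, so \eqref{formal} becomes a linear decay law. We use the first pair for energy estimates and the second for pointwise estimates. Neither requires us to separate tilted from non-tilted regions.

\subsubsection{The degenerate energy and its correction}
The velocity block of the symmetriser is $\Pi=\Id-v\otimes v$, whose smallest eigenvalue is $\Gamma^{-2}$. This causes two difficulties. First, the anisotropy of the geometry rotates $v$, and the time derivative of $\Pi$ is too large by a factor $\Gamma$. We show that this term cancels against the linear part of the velocity equation (Lemma \ref{lem:structure}). Second, a degenerate energy does not control the commutators. As in \cite{FOOW}, though for a different purpose, we add a correction of one order lower (Definition \ref{def:energy}).

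Spikes make high derivatives grow, so we allow a fixed power of time for each derivative. Condition \eqref{fluidcond} says that $\Gamma$ grows more slowly than the coordinate size of the particle horizon shrinks, and this pays for all the losses.

Our treatment of the geometry follows earlier work. The hyperbolicity of harmonic slicing goes back to \cite{CBR}. The scalar field was used as a time function in \cite{BO21}, and together with orthonormal frames on truncated cones in \cite{BOZ,Zh}. The use of the structure coefficients of a Fermi-propagated frame is from \cite{FRS}. The interpolation between pointwise bounds and singular energies is from \cite{RS22,FRS}.

\subsection{Conclusions}
For every sound speed strictly between zero and the speed of light, the fluid is negligible at the big bang of a perturbed FLRW solution. This remains true when the fluid becomes null and forms spikes. The value $K=1/d$ is thus a threshold for the fluid but not for the geometry.

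We do not treat dust, $K=0$. We also do not claim that \eqref{fluidcond} is optimal. For radiation in three dimensions it reads $\max q_I<3/5$, and the remaining subcritical exponents are open.

\section{Transformation of the Euler Equations}

\subsection{The conformal frame}

\begin{Def}[Harmonic time and the variables $E,\kappa,\gamma,A$]
We consider solutions of \eqref{EES} of the form
\begin{equation}\label{gauge}
g=-n^2d\tau^2+\bar g,\qquad \Box_g\tau=0,\qquad \phi=\varsigma\tau,
\end{equation}
where $\bar g$ is a $\tau$-dependent metric on $\Sigma$ and $\varsigma\geq0$ is a constant. The time $\tau$ increases towards the singularity. Let $e_0=n^{-1}\pt$. Let $e_I$ be a local $\bar g$-orthonormal frame for which $\nabla_{e_0}e_I$ is parallel to $e_0$, and put $k_{IJ}=-g(\nabla_{e_I}e_0,e_J)$. We define
\begin{equation*}
E_I=ne_I=E_I^i\partial_i,\qquad \kappa_{IJ}=nk_{IJ},\qquad \gamma_{IJB}=n\,g(\nabla_{e_I}e_J,e_B),\qquad A_I=E_I\log n,
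\end{equation*}
and we abbreviate $X=(\gamma,A)$ and $L=(\tr\kappa)\Id-\kappa$.
\end{Def}

In these variables the connection is
\begin{equation}\label{conn}
\begin{aligned}
\nabla_{\pt}e_0&=A_Ie_I,& \nabla_{\pt}e_I&=A_Ie_0,\\
\nabla_{E_I}e_0&=-\kappa_{IJ}e_J,\qquad& \nabla_{E_I}e_J&=\gamma_{IJB}e_B-\kappa_{IJ}e_0 .
\end{aligned}
\end{equation}
Hence $[\pt,e_I]=\kappa_{IJ}e_J$. The condition $\Box_g\tau=0$ says that $\sqrt{\det\bar g}/n$ is independent of $\tau$. It follows that
\begin{equation}\label{nE}
\pt\log n=-\tr\kappa,\qquad \pt E_I^i=-L_{IJ}E_J^i .
\end{equation}

\subsection{The Euler equations in the new variables}
Since \eqref{EES} is invariant under $u\mapsto-u$, we may write
\begin{equation*}
u=\Gamma(e_0+v_Ie_I)=\Gamma n^{-1}D,\qquad D:=\pt+v_IE_I,\qquad \Gamma=(1-|v|^2)^{-1/2}.
\end{equation*}

\begin{Def}[Fluid variables $Z,\mu,\psi$]
Let $\nu=\rho^{1/(1+K)}$ and $h=\nu^K$. We define
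\begin{equation*}
m=nh,\qquad z=m\Gamma v,\qquad Z=(m,z),\qquad \mu=m\Gamma^K,\qquad \psi=\log(n\nu\Gamma),
\end{equation*}
together with
\begin{equation*}
H=|Z|=m\Gamma,\qquad s=\Gamma^{-1},\qquad b=K^{-1}-|v|^2,\qquad \Pi=\Id-v\otimes v,\qquad \Omega=n^2\rho\Gamma^2 .
\end{equation*}
\end{Def}

Note that $(s,v)=Z/|Z|$ is a unit vector, that $m\leq\mu\leq H$, and that $b\geq K^{-1}-1>0$. The definitions give
\begin{equation}\label{alg}
\mu=m^{1-K}H^K=n^{1-K}e^{K\psi},\qquad \Omega=e^\psi H=(m/n)^{\frac{1-K}K}H^2 .
\end{equation}
From $dH=s\,dm+v\cdot dz$ we obtain
\begin{equation}\label{diff}
H\,dv=\Pi\,dz-s\,v\,dm,\qquad m\,d\log\mu=K\,(b\,dm+s\,v\cdot dz).
\end{equation}

\begin{lem}[Equations for $\psi$, $\mu$ and $z$]\label{lem:Euler}
The Euler equations imply
\begin{align}
D\psi+E_Iv_I&=-\gamma_{QIQ}v_I,\label{psi}\\
D\log\mu+KE_Iv_I&=f,\label{mu}\\
Dz_I+sE_Im&=\Lambda_{IJ}z_J,\label{z}
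\end{align}
where
\begin{align*}
f&=-(1-K)\tr\kappa+\big((1-K)A_I-K\gamma_{QIQ}\big)v_I,\\
\Lambda_{IJ}&=-L_{IJ}+v_IA_J-A_Iv_J-v_Q\gamma_{QJI}.
\end{align*}
\end{lem}

\begin{proof}
As $\rho>0$, the equation $\Div_gT=0$ is equivalent to
\begin{equation}\label{Euler}
\Div_g(\nu u)=0,\qquad \nabla_u(hu)+\nabla h=0 .
\end{equation}
We have $\nu u=n^{-2}e^\psi D$, and $\sqrt{\det\bar g}/n$ is independent of $\tau$. The first equation therefore reads $\pt e^\psi+n\Div_{\bar g}(e^\psi v_Ie_I)=0$, which is \eqref{psi}. Equation \eqref{mu} follows from \eqref{alg} and $D\log n=-\tr\kappa+v\cdot A$.

Next, $hu=n^{-1}(He_0+z_Je_J)$ and $\nabla_D(hu)=-ns\nabla h$. By \eqref{conn}, the $e_I$-component of this equation, multiplied by $n$, is
\begin{equation*}
Dz_I-z_ID\log n+HA_I-\kappa_{IJ}z_J+v_Q\gamma_{QJI}z_J=-s(E_Im-mA_I).
\end{equation*}
Since $H-sm=v\cdot z$ and $(v\cdot A)z=(A\cdot z)v$, this is \eqref{z}.
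\end{proof}

\begin{lem}[Block diagonal form]\label{lem:block}
Let $f_1=b^{-1}(K^{-1}f+v\cdot Lv)$. Then
\begin{equation}\label{Z}
DZ+\Ac^IE_IZ=(f_1m,\ \Lambda z),
\end{equation}
where, for $\xi=(\xi_m,\xi_z)$ and the standard basis $\mathbf e_I$ of $\mathbb R^d$,
\begin{equation*}
\Ac^I\xi=\Big(b^{-1}\big(s(\Pi\xi_z)_I-2s^2v_I\xi_m\big),\ s\,\xi_m\mathbf e_I\Big).
\end{equation*}
With $S=\diag(b,\Pi)$, each $S\Ac^I$ is symmetric and its $zz$-block is zero. The matrices $S$ and $\Ac^I$ are smooth on $\mathbb R^{1+d}\setminus\{0\}$ and homogeneous of degree zero in $Z$.
\end{lem}

\begin{proof}
Multiply \eqref{mu} by $m/K$ and use \eqref{diff}. This gives
\begin{equation*}
bDm+s\,v\cdot Dz+s\Pi_{IJ}E_Iz_J-s^2v_IE_Im=K^{-1}fm .
\end{equation*}
The matrix $\Lambda+L$ is antisymmetric and $sz=mv$. So \eqref{z} yields $s\,v\cdot Dz=-s^2v_IE_Im-m\,v\cdot Lv$, and \eqref{Z} follows. The remaining claims are read off from
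\begin{equation*}
\langle\xi',S\Ac^I\xi\rangle=s\,\xi_m'(\Pi\xi_z)_I+s\,\xi_m(\Pi\xi_z')_I-2s^2v_I\xi_m\xi_m' .\qedhere
\end{equation*}
\end{proof}

\begin{rem}
In \cite{FOOW} the logarithmic density and the velocity are written as $\mathsf a(m,|z|^2)$ and $\mathsf b(m)z$, where we call their scalar unknown $m$. The off-diagonal blocks of the symmetriser vanish to first order if $K\partial_1\mathsf a\,(2\partial_2\mathsf a+\mathsf b^2)+\mathsf b\mathsf b'=0$. Our variables correspond to the solution $\mathsf a=K^{-1}\log m$, $\mathsf b=1/m$, for which the cancellation is exact. The second condition of \cite{FOOW}, which concerns the spatial coefficients, is not needed here because $E$ decays. The vector $hu$ is the classical enthalpy current \cite{Li}.
\end{rem}

\section{The Coupled Equations near a Kasner Background}

\begin{Def}[Admissible matrices]
A symmetric matrix $\ko$ is \emph{admissible} if $\tr\ko>0$ and the eigenvalues $q_I$ of $\ko/\tr\ko$ satisfy \eqref{subcrit} and \eqref{fluidcond}. These matrices form an open set.
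\end{Def}

\begin{Def}[Synchronised data]
\emph{Synchronised data} consist of a smooth function $n>0$ on $\Sigma$, a constant $\varsigma\geq0$, and smooth initial data for \eqref{EES} that satisfy the constraints and have $\rho>0$, $\phi=0$ and $e_0\phi=\varsigma/n$. On their development, $\tau$ is the solution of $\Box_g\tau=0$ with $\tau=0$ and $e_0\tau=1/n$ on $\Sigma$. Thus $\phi=\varsigma\tau$.
\end{Def}

Let $\Bb_r\subset\mathbb R^d$ be the closed ball of radius $r$. We use the norms $\|F\|_{C^j}=\sup(\sum_{|\beta|\leq j}|\partial^\beta F|^2)^{1/2}$, applied to components. We denote by $V$ the restriction of the one-form $hu^\flat$ to the level sets of $\tau$.

\begin{thm}\label{thm:main}
Let $d\geq2$, $0<K<1$, and let $\Kc$ be a compact set of admissible matrices. There is an integer $N$ such that for every $M\geq1$ the following holds for all sufficiently small $\ep>0$.

Consider synchronised data on $\Sigma$, and finitely many charts whose ranges contain $\Bb_2$ and whose open unit balls cover $\Sigma$. Suppose that in each chart there are an orthonormal frame and a matrix $\ko\in\Kc$ such that, on $\Bb_2$,
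\begin{equation}\label{data}
\begin{aligned}
\|\kappa-\ko\|_{C^N}+\|E\|_{C^N}+\|X\|_{C^N}+\|n^2\rho\|_{C^0}&\leq\ep,\\
\|\partial\log n\|_{C^{N-1}}+\|\partial\log\rho\|_{C^{N-1}}+\|\Gamma v\|_{C^N}&\leq M .
\end{aligned}
\end{equation}
Then:
\begin{enumerate}[(i)]
\item The part of the maximal globally hyperbolic development on the side of $e_0$ is $[0,\infty)\times\Sigma$, and the solution has the form \eqref{gauge} there.
\item In each chart there is a $C^1$ field $\kappa_\infty$ of admissible matrices on $\Bb_1$ with $(\tr\kappa_\infty)^2-|\kappa_\infty|^2=\varsigma^2$ and $\|\kappa_\infty-\ko\|_{C^1}\leq C\ep^{1/2}$, such that
\begin{equation*}
\|\kappa-\kappa_\infty\|_{C^1}+\|E\|_{C^1}+\|X\|_{C^1}+\|\Omega\|_{C^0}\leq Ce^{-c\tau}.
\end{equation*}
The constants $c,C>0$ depend only on $d,K,\Kc,M$.
\item The function $\log n+\tau\tr\kappa_\infty$ is bounded, and $n^4$ times the Kretschmann scalar converges uniformly to a positive function. Timelike curves in $[0,\infty)\times\Sigma$ have uniformly bounded length, and there is no $C^2$ extension across $\tau=\infty$.
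\item The function $\psi$ is bounded, and $V$ converges uniformly to a continuous one-form $V_\infty$. If $dV\neq0$ on a dense set at $\tau=0$, then $V_\infty\neq0$ on an open dense set. If $q_-(x)$ and $q_+(x)$ are the smallest and largest eigenvalues of $\kappa_\infty/\tr\kappa_\infty$, then
\begin{equation}\label{tilt}
n^{K-q_-}|V|\lesssim\Gamma^{1-K}|v|\lesssim n^{K-q_+}.
\end{equation}
Here $|V|$ is measured in a fixed metric, and the implicit constants depend on the solution.
\end{enumerate}
\end{thm}

The proof occupies the rest of this section, Section \ref{sec:high} and Section \ref{sec:global}.

\subsection{Evolution equations for the geometry}

\begin{Def}[Geometric unknown $U$]
We put $Y_J=\gamma_{QJQ}+A_J$ and $\cs_{IJB}=\gamma_{IJB}-\gamma_{JIB}$. The unknown $U=(\kappa,\gamma,Y)$ takes values in the space of triples with $\kappa_{IJ}=\kappa_{JI}$ and $\gamma_{IJB}=-\gamma_{IBJ}$. We give this space the Euclidean norm $|U|^2=|\kappa|^2+\frac12|\gamma|^2+|Y|^2$.
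\end{Def}

By the Koszul formula, $2\gamma_{IJB}=\cs_{IJB}-\cs_{JBI}+\cs_{BIJ}$. So $X$, $(\cs,A)$ and $(\gamma,Y)$ are related by constant linear isomorphisms.

\begin{lem}[The reduced Einstein equations]\label{lem:Einstein}
Solutions of the form \eqref{gauge} satisfy
\begin{align}
\pt\cs_{IJB}&=E_I\kappa_{JB}-E_J\kappa_{IB}-(\tr\kappa)\cs_{IJB}+\kappa_{IQ}\cs_{QJB}+\kappa_{JQ}\cs_{IQB}-\kappa_{BQ}\cs_{IJQ},\label{c}\\
\pt A_I&=-E_I\tr\kappa-L_{IJ}A_J,\label{A}
\end{align}
and
\begin{subequations}\label{Usys}
\begin{align}
\pt\kappa_{IJ}&=E_Q\gamma_{(IJ)Q}-E_{(I}Y_{J)}+X*X-\Omega\Big((1+K)v_Iv_J+\tfrac{1-K}{d-1}s^2\delta_{IJ}\Big),\label{kappa}\\
\pt\gamma_{IJB}&=E_B\kappa_{IJ}-E_J\kappa_{IB}+\kappa*X,\label{gamma}\\
\pt Y_J&=-E_Q\kappa_{QJ}+\kappa*X+2(1+K)\Omega v_J .\label{Y}
\end{align}
\end{subequations}
The system \eqref{Usys} has the form $\pt U+\Gs^IE_IU=U*X+\Omega\,\Theta(s,v)$, with constant symmetric matrices $\Gs^I$ and a polynomial $\Theta$.
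\end{lem}

\begin{proof}
Equation \eqref{A} follows from \eqref{nE}. For \eqref{c}, take the bracket of $\pt$ with $[e_I,e_J]=n^{-1}\cs_{IJB}e_B$ and use the Jacobi identity. The Koszul formula then gives \eqref{gamma}.

The Einstein equations read
\begin{equation*}
\Ric[g]=\varsigma^2d\tau\otimes d\tau+(1+K)\rho\,u^\flat\otimes u^\flat+\tfrac{1-K}{d-1}\rho\,g .
\end{equation*}
In our frame the ADM evolution equation is
\begin{equation*}
\pt k_{IJ}=-\bar\nabla_I\bar\nabla_Jn+n\big(\Ric[\bar g]_{IJ}+(\tr k)k_{IJ}-\Ric[g]_{IJ}\big).
\end{equation*}
When we pass to $\kappa=nk$, the quadratic term cancels by \eqref{nE}. Moreover,
\begin{equation*}
n\bar\nabla_I\bar\nabla_Jn=E_IA_J-\gamma_{IJB}A_B,\qquad n^2\Ric[\bar g]_{IJ}=E_Q\gamma_{IJQ}-E_I\gamma_{QJQ}+X*X .
\end{equation*}
Symmetrising in $I,J$ gives \eqref{kappa}. From \eqref{gamma} and \eqref{A} we get $\pt Y_J=E_Q\kappa_{QJ}-2E_J\tr\kappa+\kappa*X$. The momentum constraint
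\begin{equation}\label{mom}
E_Q\kappa_{QJ}-E_J\tr\kappa=\kappa*X+(1+K)\Omega v_J
\end{equation}
turns this into \eqref{Y}. Finally,
\begin{equation*}
-\langle U',\Gs^QU\rangle=\kappa'_{IJ}\gamma_{IJQ}+\kappa_{IJ}\gamma'_{IJQ}-\kappa'_{QJ}Y_J-\kappa_{QJ}Y'_J
\end{equation*}
is symmetric in $U$ and $U'$.
\end{proof}

\subsection{Local theory and the bootstrap}\label{sec:boot}
In wave coordinates \eqref{EES} reduces to a quasilinear symmetric hyperbolic system. We use two standard consequences, for which see \cite{CB,Ri}.

First, smooth data with $\rho>0$ that satisfy the constraints have a smooth maximal globally hyperbolic development, unique up to isometry. Second, Cauchy stability holds. That is, given a compact slab of a smooth solution and an integer $j$, data that are close enough in a sufficiently high Sobolev norm produce solutions that are $C^j$-close on the slab, after a suitable identification.

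For synchronised data, $\nabla\tau$ is timelike near $\Sigma$. The flow of $\nabla\tau/g(\nabla\tau,\nabla\tau)$ puts the solution in the form \eqref{gauge} on a maximal region $[0,\tau_+)\times\Sigma$.

Until the end of Section \ref{sec:high} we work in one of the charts. Multiplying $\tau$ by $\tr\ko$ divides $n,\kappa,E,X$ by $\tr\ko$ and preserves the form of all equations. After this rescaling and a constant rotation of the frame, we may assume
\begin{equation*}
\ko=\diag(q_1,\dots,q_d),\qquad \tr\ko=1 .
\end{equation*}
This changes $\ep$ only by a factor depending on $\Kc$.

\begin{Def}[Exponents]
Let $q_*$ be the maximum of $K$ and of all eigenvalues of the matrices $\ko/\tr\ko$, $\ko\in\Kc$. Since $K(2-K)<1$, we have $q_*<1/(2-K)$. This is equivalent to $(q_*-K)/(1-K)<1-q_*$. We fix $\delta>0$ so small that
\begin{equation*}
\alpha=1-q_*-\delta,\qquad \sigma_0=\frac{q_*-K+2\delta}{1-K},\qquad \sigma=\sigma_0+\delta
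\end{equation*}
satisfy, uniformly over $\Kc$,
\begin{equation}\label{exp}
\sigma+2\delta\leq\alpha,\qquad 1-q_I-q_J+q_B\geq2\delta\quad(I\neq J).
\end{equation}
\end{Def}

We put $t=e^{-\tau}$. All norms and integrals at time $\tau$ are taken over $\Bb_{R(\tau)}$, where $R(\tau)=1+t^\alpha$.

Constants $C_*$ depend only on $d,K,\Kc$. Constants $C$ may also depend on $M$, and constants $C_j$ also on $j$. None of them depends on $\ep\leq1$ or on $\tau$. The integer $N$ is fixed in Proposition \ref{prop:energy} in terms of $d,K,\Kc$.

\begin{Def}[Rescaled unknown $W$]
Let $c_0=\|(\mu,z)\|_{C^1}$ at $\tau=0$. We define
\begin{equation*}
(\hat Z,\hat\mu,\hat H)=c_0^{-1}t^{-\alpha}(Z,\mu,H),\qquad \hat E=\ep^{-1}t^{-\alpha}E,\qquad \hat\ell=t^{\sigma_0}\log\frac n{n(0,0)},
\end{equation*}
and we write $\hat Z=(\hat m,\hat z)$ and $W=(U,\hat E,\hat\ell,\hat Z)$.
\end{Def}

By \eqref{data}, the initial values of $m/m(0,0)$ and its reciprocal are bounded in $C^N$ in terms of $M$. Hence $c_0$ is comparable to $m(0,0)$, and
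\begin{equation}\label{init}
\|W(0)\|_{C^N}\leq C_N,\qquad \mu_0:=\min\hat\mu(0)\geq C^{-1}.
\end{equation}

We assume that on some interval $[0,\tau_1]$, $\tau_1<\tau_+$,
\begin{equation}\label{boot}
\begin{gathered}
\|\kappa-\ko\|_{C^1}+t^{-\delta}\|X\|_{C^1}\leq\ep^{1/2},\qquad \|\hat E\|_{C^1}\leq2,\qquad \|(\hat\mu,\hat z)\|_{C^1}\leq2,\\
\hat\mu\geq\tfrac12\mu_0\,t^{(1-K)\sigma_0},
\end{gathered}
\end{equation}
and
\begin{equation}\label{boot2}
\|W\|_{C^2}\leq\ep^{-1/4}t^{-\sigma-\delta}.
\end{equation}
For small $\ep$ these inequalities hold strictly at $\tau=0$. They are in force until the end of Section \ref{sec:high}. We will use \eqref{boot2} through its consequence
\begin{equation}\label{boot3}
\ep t^\alpha\|W\|_{C^2}\leq\ep^{3/4}t^\delta .
\end{equation}

Write $D=\pt+w^i\partial_i$ with $w^i=v_IE_I^i$. For small $\ep$ we have $|w|\leq2\ep t^\alpha<-R'(\tau)$. So integral curves of $D$ and of $\pt$, followed towards $\tau=0$, stay in the region $|x|\leq R(\tau)$.

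\begin{lem}[Pointwise bounds]\label{lem:point}
We have $|U|+|\hat E|+\hat H\leq C_*$ and
\begin{gather}
\|W\|_{C^1}\leq C,\qquad \hat H\geq\hat m\geq C^{-1}t^{\sigma_0},\label{p1}\\
\hat H\,|\partial(s,v)|\leq C,\qquad \hat H\,|\partial^2v|\leq C\big(\|W\|_{C^2}+t^{-\sigma_0}\big),\qquad \|w\|_{C^1}\leq C\ep t^\delta,\label{p2}\\
|D\psi|\leq C\ep^{1/2}t^\delta,\qquad \Omega\leq C\ep t^\alpha .\label{p3}
\end{gather}
\end{lem}

\begin{proof}
Since $m\leq\mu$, we have $\hat H\leq2$, and \eqref{diff} gives $(1-K)|\partial\hat m|\leq|\partial\hat\mu|+|\partial\hat z|$. By \eqref{nE}, $\|\hat\ell\|_{C^1}\leq Ct^{\sigma_0}(1+\tau)\leq C$. The lower bound on $\hat m$ follows from $\hat m^{1-K}=\hat\mu\hat H^{-K}$. This proves \eqref{p1}.

The bounds \eqref{p2} hold because $(s,v)=\hat Z/\hat H$ and $\alpha-\sigma_0\geq\delta$. Then \eqref{psi} gives the bound on $D\psi$. In particular, $\psi$ changes by at most $C$ along an integral curve of $D$. On such a curve \eqref{alg} yields
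\begin{equation*}
\Omega(\tau)\leq C\,\Omega(0)\,t^\alpha\hat H(\tau)/\hat H(0),
\end{equation*}
where $\Omega(0)\leq C\ep$ and $\hat H(0)\geq\mu_0$.
\end{proof}

\subsection{Estimates of lower order}

\begin{prop}\label{prop:low}
If $\ep$ is small, all inequalities in \eqref{boot} hold strictly on $[0,\tau_1]$, and
\begin{equation}\label{dkappa}
\|\pt\kappa\|_{C^1}\leq C\ep^{3/4}t^\delta .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{alg} and Lemma \ref{lem:point}, $\|\Omega\,\Theta\|_{C^1}\leq C\ep t^{\alpha-\sigma_0}$. Together with \eqref{kappa}, \eqref{boot} and \eqref{boot3}, this gives \eqref{dkappa}. Hence $\|\kappa-\ko\|_{C^1}\leq C\ep^{3/4}$.

For the other variables we use the following observation. Suppose $\mathcal DF=-\Lambda_0F+G$, where $\mathcal D$ is $\pt$ or $D$, and $\Lambda_0\geq\delta$ is a constant diagonal matrix. Integrating the equations for $(F,\partial F)$ along $\mathcal D$ gives
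\begin{equation}\label{ode}
\|F(\tau)\|_{C^1}\leq\|F(0)\|_{C^1}+C\sup_{[0,\tau]}\big(\|G\|_{C^1}+\|w\|_{C^1}\|F\|_{C^1}\big).
\end{equation}
In the three applications below the last product is at most $C\ep$.

First take $F=t^{-\delta}(\cs,A)$. By \eqref{c} and \eqref{A}, the entries of $\Lambda_0$ are $1-q_I-q_J+q_B-\delta$ with $I\neq J$, and $1-q_I-\delta$. They are at least $\delta$ by \eqref{exp}. The error $G=(\kappa-\ko)*F+t^{-\delta}E*\partial\kappa$ has $C^1$ norm at most $C\ep^{3/4}$. Thus $\|X\|_{C^1}\leq C\ep^{3/4}t^\delta$.

Next take $F=\hat E$. By \eqref{nE}, the entries of $\Lambda_0$ are $q_*-q_I+\delta$, and $G=(\kappa-\ko)*\hat E$. Thus $\|\hat E\|_{C^1}\leq1+C\ep^{1/2}$.

Finally take $F=(\hat\mu,\hat z)$ and $\mathcal D=D$. By Lemma \ref{lem:Euler}, the entries of $\Lambda_0$ are $q_*-K+\delta$ and $q_*-q_I+\delta$, and
\begin{equation*}
G=\big((f+1-K)\hat\mu,\ (\Lambda+\Id-\ko)\hat z\big)-\big(K\hat\mu E_Iv_I,\ s(E_I\hat m)\mathbf e_I\big).
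\end{equation*}
The coefficients in the first bracket are linear in $(\kappa-\ko,X)$ and polynomial in $v$. Since $\hat\mu,|\hat z|\leq\hat H$, \eqref{p2} shows that this bracket has $C^1$ norm at most $C\ep^{1/2}$. By \eqref{p1}, \eqref{p2} and \eqref{boot3}, the second bracket has $C^1$ norm at most
\begin{equation*}
C\ep t^\alpha\big(\|W\|_{C^2}+t^{-\sigma_0}\big)\leq C\ep^{3/4}.
\end{equation*}
Thus $\|(\hat\mu,\hat z)\|_{C^1}\leq1+C\ep^{1/2}$ by \eqref{ode}.

For the lower bound, \eqref{mu} gives
\begin{equation*}
D\log\hat\mu\geq-(q_*-K+\delta)-C\ep^{1/2}\geq-(1-K)\sigma_0 .
\end{equation*}
Therefore $\hat\mu\geq\mu_0t^{(1-K)\sigma_0}$.
\end{proof}

\section{Energy Estimates of Higher Order}\label{sec:high}

It remains to improve \eqref{boot2}. By \eqref{nE} and Lemmas \ref{lem:block} and \ref{lem:Einstein}, the unknown $W=(U,\hat E,\hat\ell,\hat Z)$ solves
\begin{equation}\label{W}
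\pt W+\Cc^i\partial_iW=\Fc,\qquad \Cc^i=\Cc_1^i+\Cc_2^i,
\end{equation}
where
\begin{gather*}
\Cc_1^i=\diag(0,0,0,w^i\Id),\qquad \Cc_2^i=E_I^i\diag(\Gs^I,0,0,\Ac^I),\\
\Fc=\Big(U*X+\Omega\,\Theta,\ \ (\alpha-L)\hat E,\ \ -\sigma_0\hat\ell-t^{\sigma_0}\tr\kappa,\ \ (\alpha+f_1)\hat m,\ \ (\alpha+\Lambda)\hat z\Big).
\end{gather*}
As $\pt=-t\partial_t$, this is a Fuchsian system with singular time $t=0$. We regard $\Cc^i$ and $\Fc$ as functions of $(\tau,W)$, using $E=\ep t^\alpha\hat E$ and the last formula in \eqref{alg}. Thus $\Omega$ is a positive function of $\tau$ times
\begin{equation}\label{Omega}
\hat m^{\frac{1-K}K}\,\hat H^2\exp\big(-\tfrac{1-K}K\,t^{-\sigma_0}\hat\ell\,\big).
\end{equation}

\subsection{The coefficient matrices}

\begin{Def}[The degenerate norm]
Let $\Sc=\diag(\Id,\Id,1,S)$. For a vector $\xi=(\xi_U,\xi_E,\xi_\ell,\xi_m,\xi_z)$ we put $|\xi|_\Sc^2=\langle\xi,\Sc\xi\rangle$.
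\end{Def}

The matrices $\Sc\Cc^i$ are symmetric. Since $s^2\leq\Pi\leq1$ and $s=\hat m/\hat H$,
\begin{equation}\label{norms}
|\Sc\xi|\leq C_*|\xi|_\Sc,\qquad |\xi|_\Sc\leq C_*|\xi|,\qquad \frac{|\xi|}{\hat H}\leq C_*\frac{|\xi|_\Sc}{\hat m}\leq Ct^{-\sigma_0}|\xi|_\Sc .
\end{equation}

\begin{lem}\label{lem:symbol}
Along the solution, for $r\geq1$ and every vector $\xi$,
\begin{gather}
|\partial_W^r\Cc^i|\leq C_r\,\ep t^{\alpha-r\sigma_0},\qquad |\partial_W^r\Fc|\leq C_r\,t^{-(r-1)\sigma_0},\label{s1}\\
|\partial_W\Cc^i|\,|\xi|\leq Ct^\delta|\xi|_\Sc,\qquad |\Cc_2^i\xi|\leq C\ep t^\alpha|\xi|_\Sc .\label{s2}
\end{gather}
\end{lem}

\begin{proof}
By homogeneity, $|\partial_W^r\Cc^i|\leq C_r\ep t^\alpha\hat H^{-r}$. With \eqref{p1} and \eqref{norms}, this gives the first inequality in each line. The second inequality in \eqref{s2} holds because $\Ac^I$ acts on $\xi_z$ only through $\Pi\xi_z$.

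The last two entries of $\Fc$ are affine in $U$, and smooth and homogeneous of degree one in $\hat Z\neq0$. Their derivatives of order $r$ are therefore bounded by $C_r\hat H^{1-r}$. By \eqref{Omega}, \eqref{p1} and \eqref{p3}, the derivatives of $\Omega\,\Theta$ of order $r$ are bounded by $C_rt^{\alpha-r\sigma_0}$. The other terms of $\Fc$ are polynomials in $W$ with bounded coefficients.
\end{proof}

The next lemma contains the cancellation on which the proof depends. It is essential that its leading constant does not involve $\Gamma$.

\begin{lem}\label{lem:structure}
We have $|\partial_W\Fc|\leq C_*+Ct^\delta$ and, for every vector $\xi$,
\begin{equation}\label{structure}
\big\langle\xi,\big(\pt\Sc+\partial_i(\Sc\Cc^i)\big)\xi\big\rangle+2\big\langle\xi,\Sc\,(\partial_W\Fc)\,\xi\big\rangle\leq(C_*+Ct^\delta)\,|\xi|_\Sc^2 .
\end{equation}
\end{lem}

\begin{proof}
Write $\hat\Lambda=\alpha+\Lambda$, so that $|\hat\Lambda|\leq C_*$.

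\emph{Step 1: the source.} We claim that
\begin{equation}\label{step1}
\big|(\partial_W\Fc)\,\xi-(0,0,0,0,\hat\Lambda\xi_z)\big|\leq(C_*+Ct^\delta)\,|\xi|_\Sc .
\end{equation}
The polynomial terms in the first three entries of $\Fc$ do not involve $\hat z$, so they contribute at most $C_*|\xi|_\Sc$. By \eqref{Omega} and \eqref{norms}, the variation of $\Omega\,\Theta$ is at most
\begin{equation*}
C\Omega\big(|\xi_m|/\hat m+|\xi|/\hat H+t^{-\sigma_0}|\xi_\ell|\big)\leq Ct^{\alpha-\sigma_0}|\xi|_\Sc .
\end{equation*}
The coefficients $f_1$ and $\Lambda$ are smooth functions of $U$ and of $v$ in the closed unit ball. By \eqref{diff}, the variation $\dot v$ of $v$ satisfies $\hat H|\dot v|=|\Pi\xi_z-s\xi_mv|\leq C_*|\xi|_\Sc$. In the last two entries of $\Fc$ it is multiplied by $\hat m$ or $\hat z$, which are bounded by $\hat H$. This proves \eqref{step1}, and with it the bound on $|\partial_W\Fc|$.

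\emph{Step 2: the spatial coefficients.} We have
\begin{equation*}
\pt\Sc+\partial_i(\Sc\Cc^i)=\diag\big((\partial_iE_I^i)\Gs^I,\ 0,\ 0,\ DS+(\partial_iw^i)S+\partial_i(E_I^iS\Ac^I)\big).
\end{equation*}
The terms $(\partial_iE_I^i)\Gs^I$ and $(\partial_iw^i)S$ contribute at most $Ct^\delta|\xi|_\Sc^2$. The matrix $\partial_i(E_I^iS\Ac^I)$ has norm at most $Ct^\alpha/\hat H$, and its $zz$-block vanishes. By \eqref{norms}, it contributes at most $Ct^\alpha|\xi_m||\xi|/\hat H\leq Ct^\delta|\xi|_\Sc^2$.

\emph{Step 3: the transport term.} By \eqref{p1}, $|\Ac^IE_I\hat Z|\leq Ct^\alpha\leq Ct^\delta\hat m$. Hence \eqref{W} gives
\begin{equation*}
D\hat z=\hat\Lambda\hat z+\zeta,\qquad |\zeta|\leq Ct^\delta\hat m,\qquad |D\log\hat m|+|D\log\hat H|+|Db|\leq C_*+Ct^\delta .
\end{equation*}
Since $DS=\diag(Db,D\Pi)$, it only remains to prove that
\begin{equation}\label{step3}
\langle y,(D\Pi)y\rangle+2\langle y,\Pi\hat\Lambda y\rangle\leq(C_*+Ct^\delta)\langle y,\Pi y\rangle\qquad\text{for all }y\in\mathbb R^d .
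\end{equation}
Extend $y$ along the integral curve of $D$ by solving $Dy=\hat\Lambda y$. The left side of \eqref{step3} is then $D\langle y,\Pi y\rangle$. Put $\omega=\hat z\wedge y:=(\hat z\otimes y-y\otimes\hat z)/\sqrt2$. Lagrange's identity and the product rule give
\begin{equation*}
\hat H^2\langle y,\Pi y\rangle=\hat m^2|y|^2+|\omega|^2,\qquad D\omega=\hat\Lambda\omega+\omega\hat\Lambda^{\mathsf T}+\zeta\wedge y .
\end{equation*}
Consequently $|D(\hat my)|\leq(C_*+Ct^\delta)\hat m|y|$ and $|D\omega|\leq C_*|\omega|+Ct^\delta\hat m|y|$. Together with the bound on $D\log\hat H$, this proves \eqref{step3}.
\end{proof}

\subsection{The corrected energy}

\begin{Def}[Corrected energy]\label{def:energy}
Let $\lambda=t^{-\sigma}$. For $j\geq4$ we define
\begin{equation*}
\Ec_j=\lambda^{-2(j-1)}\sum_{|\beta|=j}\int|\partial^\beta W|_\Sc^2\,dx+\lambda^{-2(j-2)}\sum_{|\beta|=j-1}\int|\partial^\beta W|^2\,dx .
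\end{equation*}
\end{Def}

The second term is the correction. It is not degenerate. Since $\|\partial W\|_{L^2}\leq C$, interpolation gives
\begin{equation}\label{interp}
\|\partial W\|_{H^k}\leq C_j\lambda^k(1+\Ec_j)^{1/2},\qquad 0\leq k\leq j-2 .
\end{equation}
We also use Moser's inequality \cite[Chapter 13, \S3]{Ta}:
\begin{equation}\label{Moser}
\big\|\,|\partial^{k_1}F|\cdots|\partial^{k_r}F|\,\big\|_{L^2}\leq C_{k,r}\|F\|_{L^\infty}^{r-1}\|F\|_{H^k},\qquad k=k_1+\dots+k_r .
\end{equation}
By extension and scaling, it holds uniformly on balls of radius between $1$ and $2$.

\begin{lem}[Commutators]\label{lem:comm}
Let $|\beta|=l\in\{j-1,j\}$. Then
\begin{equation*}
\pt\partial^\beta W+\Cc^i\partial_i\partial^\beta W=(\partial_W\Fc)\,\partial^\beta W+\mathcal R_\beta,\qquad \|\mathcal R_\beta\|_{L^2}\leq C_jt^\delta\lambda^{l-1}(1+\Ec_j)^{1/2}.
\end{equation*}
\end{lem}

\begin{proof}
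By the chain rule, $\mathcal R_\beta$ is a sum of terms of the two types
\begin{align*}
\mathrm I&=(\partial_W^r\Fc)\,\partial^{l_1}W\cdots\partial^{l_r}W,&l_1+\dots+l_r&=l,\\
\mathrm{II}&=(\partial_W^{r-1}\Cc^i)\,\partial^{l_1}W\cdots\partial^{l_r}W,&l_1+\dots+l_r&=l+1,
\end{align*}
where $r\geq2$ and $l_1,\dots,l_r\geq1$.

For type I we apply \eqref{Moser} to $F=\partial W$ with $k=l-r\leq j-2$. By \eqref{s1} and \eqref{interp},
\begin{equation*}
\|\mathrm I\|_{L^2}\leq C_jt^{-(r-1)\sigma_0}\lambda^{l-r}(1+\Ec_j)^{1/2}=C_jt^{(r-1)\delta}\lambda^{l-1}(1+\Ec_j)^{1/2}.
\end{equation*}
For type II we have $k=l+1-r\leq j-2$, unless $l=j$ and $r=2$. Outside that case the same argument gives
\begin{equation*}
\|\mathrm{II}\|_{L^2}\leq C_jt^{\alpha-(r-1)\sigma_0}\lambda^{l+1-r}(1+\Ec_j)^{1/2}\leq C_jt^{\alpha-\sigma}\lambda^{l-1}(1+\Ec_j)^{1/2}.
\end{equation*}
This suffices by \eqref{exp}.

Now let $l=j$ and $r=2$. If one of $l_1,l_2$ equals $j$, the other equals $1$. Then \eqref{s2} gives $|\mathrm{II}|\leq Ct^\delta\sum_{|\beta'|=j}|\partial^{\beta'}W|_\Sc$, which is controlled by the first term of $\Ec_j$. Otherwise $l_1,l_2\geq2$, and we apply \eqref{Moser} to $F=\partial^2W$ with $k=j-3$. By \eqref{boot3},
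\begin{equation*}
\|\mathrm{II}\|_{L^2}\leq C_j\ep t^{\alpha-\sigma_0}\|W\|_{C^2}\|\partial W\|_{H^{j-2}}\leq C_jt^{\delta-\sigma_0}\lambda^{j-2}(1+\Ec_j)^{1/2}.
\end{equation*}
Since $t^{-\sigma_0}\leq\lambda$, the lemma follows.
\end{proof}

\begin{prop}\label{prop:energy}
There is $N=N(d,K,\Kc)$ such that, for small $\ep$ and all $j\geq N$,
\begin{equation}\label{Ebound}
1+\Ec_j(\tau)\leq C_j\big(1+\Ec_j(0)\big).
\end{equation}
The smallness required of $\ep$ does not depend on $j$. Moreover, \eqref{boot2} holds strictly on $[0,\tau_1]$.
\end{prop}

\begin{proof}
Let $\xi=\partial^\beta W$. For $|\beta|=j$, Lemmas \ref{lem:structure} and \ref{lem:comm} give
\begin{equation*}
\pt|\xi|_\Sc^2+\partial_i\langle\xi,\Sc\Cc^i\xi\rangle\leq(C_*+Ct^\delta)|\xi|_\Sc^2+C|\xi|_\Sc|\mathcal R_\beta| .
\end{equation*}
For $|\beta|=j-1$ we treat $\Cc_2^i\partial_i\xi$ as a source. By \eqref{s2} it involves only the degenerate norm of the next derivative, so
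\begin{equation*}
\pt|\xi|^2+\partial_i\langle\xi,\Cc_1^i\xi\rangle\leq(C_*+Ct^\delta)|\xi|^2+C|\xi|\Big(|\mathcal R_\beta|+t^\alpha\sum_i|\partial_i\xi|_\Sc\Big).
\end{equation*}
The two fluxes are bounded by $C\ep t^\alpha|\xi|_\Sc^2$ and $C\ep t^\alpha|\xi|^2$. Since $R'=-\alpha t^\alpha$, the boundary terms are non-positive when we integrate over $\Bb_{R(\tau)}$, provided $C\ep\leq\alpha$. Using $\pt\lambda=\sigma\lambda$ and $t^\alpha\lambda\leq t^\delta$, we obtain
\begin{equation*}
\frac d{d\tau}\Ec_j\leq\big(C_*-2(j-2)\sigma\big)\Ec_j+C_jt^\delta(1+\Ec_j),
\end{equation*}
where $C_*$ depends on neither $j$ nor $M$. We fix $N\geq d+4$ with
\begin{equation*}
2(N-2)\sigma\geq C_*,\qquad \sigma d\leq\delta(N-2-d).
\end{equation*}
As $t^\delta$ is integrable in $\tau$, Gr\"onwall's inequality gives \eqref{Ebound}.

By \eqref{init}, it follows that $\Ec_N\leq C$. Put $k=N-2-d$. Sobolev embedding and \eqref{interp} give $\|\partial W\|_{C^k}\leq C\lambda^{N-2}$. Hence
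\begin{equation*}
\|\partial W\|_{C^1}\leq C\|\partial W\|_{C^0}^{1-1/k}\|\partial W\|_{C^k}^{1/k}\leq C\lambda^{1+d/k}\leq Ct^{-\sigma-\delta}.
\end{equation*}
For small $\ep$ this improves \eqref{boot2}.
\end{proof}

\section{Proofs of the Main Theorems}

\subsection{Global existence and asymptotics}\label{sec:global}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:low} and \ref{prop:energy} and continuity, the bounds \eqref{boot}, \eqref{boot2} and \eqref{Ebound} hold on all of $[0,\tau_+)$ in each chart. We now undo the rescalings of $\tau$.

(i) Suppose $\tau_+<\infty$. By \eqref{Ebound} and \eqref{W}, all derivatives of $W$ are bounded on $[0,\tau_+)\times\Bb_1$. By \eqref{nE} and \eqref{p1}, the functions $n$, $|\det E|$ and $m$ stay away from zero. So the solution extends smoothly to $\tau=\tau_+$. After subtracting a constant from $\phi$, it induces synchronised data there.

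Solving from these data continues the solution in the form \eqref{gauge}. The continuation is smooth across $\tau_+$, since the equations determine all $\tau$-derivatives from the data. It is a globally hyperbolic development, which contradicts the maximality of $\tau_+$. Thus $\tau_+=\infty$.

A timelike curve that leaves $[0,\infty)\times\Sigma$ in the direction of $e_0$ must have $\tau\to\infty$. This cannot happen at a point of the maximal development, where $\tau$ is smooth. This proves (i).

(ii) The limit and the estimates follow from \eqref{dkappa}, \eqref{boot} and \eqref{p3}. The limit is admissible for small $\ep$. The Hamiltonian constraint reads
\begin{equation}\label{Ham}
n^2R[\bar g]+(\tr\kappa)^2-|\kappa|^2=\varsigma^2+2n^2T(e_0,e_0).
\end{equation}
Here $n^2R[\bar g]=E*\partial X+X*X$ and $n^2T(e_0,e_0)=O(\Omega)$ tend to zero. This gives the relation for $\kappa_\infty$.

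(iii) The bound on $\log n$ follows from \eqref{nE} and (ii). Timelike curves therefore have length at most $\int_0^\infty\max_\Sigma n\,d\tau<\infty$. By the Gauss and Codazzi equations, the frame components of the curvature satisfy
\begin{equation*}
n^2R_{IJBQ}=\kappa_{IB}\kappa_{JQ}-\kappa_{IQ}\kappa_{JB}+o(1),\qquad n^2R_{0IJB}=o(1).
\end{equation*}
Since $n^2\Ric[g]_{IJ}=O(\Omega)$, we also have $n^2R_{0I0J}=(L\kappa)_{IJ}+o(1)$. Let $q_I$ now denote the eigenvalues of $\kappa_\infty/\tr\kappa_\infty$. Then $n^4$ times the Kretschmann scalar converges uniformly to
\begin{equation*}
4(\tr\kappa_\infty)^4\Big(\sum_{I<J}q_I^2q_J^2+\sum_Iq_I^2(1-q_I)^2\Big).
\end{equation*}
This is positive because $q_I<1$ and $\sum q_I=1$. The Kretschmann scalar thus diverges along every curve on which $\tau\to\infty$, which excludes a $C^2$ extension.

(iv) The function $\psi$ is bounded by \eqref{p3}. Let $\Phi_\tau$ be the flow on $\Sigma$ of the vector field $w$. By \eqref{p2}, $\|w\|_{C^1}$ is integrable in $\tau$. So $\Phi_\tau$ and $\Phi_\tau^{-1}$ converge in $C^1$ to a diffeomorphism $\Phi_\infty$ and its inverse.

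The second equation in \eqref{Euler} says that $\iota_Dd(hu^\flat)=0$. Since $hu^\flat(D)=-sm$, Cartan's formula gives Kelvin's circulation theorem in the form
\begin{equation*}
\Phi_\tau^*V(\tau)=V(0)-d\int_0^\tau(sm)(\tau')\circ\Phi_{\tau'}\,d\tau' .
\end{equation*}
By Lemma \ref{lem:point}, $\|sm\|_{C^1}$ decays exponentially. Hence $V$ converges uniformly, and $\Phi_\infty^*V_\infty=V(0)-d\chi$ for some $\chi\in C^1(\Sigma)$. If $V_\infty$ vanishes on an open set $O$, then $dV(0)=0$ on $\Phi_\infty^{-1}(O)$. This proves the claim on the zeros of $V_\infty$.

For a fixed covector $\theta$, the vector $y_I=\theta(E_I)$ solves $\pt y=-Ly$. By (ii), $L$ converges at an integrable rate. With (iii) this gives $n^{1-q_-}|\theta|\lesssim|y|\lesssim n^{1-q_+}|\theta|$, uniformly in $\theta$. Now \eqref{tilt} follows from
\begin{equation*}
z_I=V(E_I),\qquad \mu=n^{1-K}e^{K\psi},\qquad |z|/\mu=\Gamma^{1-K}|v| .\qedhere
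\end{equation*}
\end{proof}

\subsection{Stability of the homogeneous solutions}

\begin{proof}[Proof of Theorem \ref{thm:FLRW}]
Write $g=-d\bar t^{\,2}+a(\bar t)^2g_0$, with $\dot a>0$ at some time. Then $\dot\phi=c_1a^{-d}$ with $c_1\neq0$, $\rho=\rho_0a^{-d(1+K)}$, and
\begin{equation}\label{Fried}
d(d-1)\dot a^2=c_1^2a^{2-2d}+2\rho_0a^{2-d(1+K)}-R[g_0].
\end{equation}
Since $\ddot a<0$, the scale factor tends to zero in the past. We take $\tau=\pm\phi$ up to a constant, so that $n=a^d/|c_1|$. Fix finitely many charts and $g_0$-orthonormal frames, and divide the frames by $a$. As $a\to0$,
\begin{equation*}
\kappa\to\ko:=(d(d-1))^{-1/2}\,\Id,\qquad E,\gamma=O(a^{d-1}),\qquad n^2\rho=O(a^{d(1-K)}),
\end{equation*}
with all spatial derivatives. The quantities $A$, $v$, $\partial n$ and $\partial\rho$ vanish. The matrix $\ko$ is admissible because $1/d\leq1/2<1/(2-K)$. So for any $\ep>0$, \eqref{data} holds strictly, with $M=1$, on a slice close enough to $a=0$.

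By Cauchy stability, a small perturbation has a level set of $\phi$ that is a spacelike graph close to this slice. After shifting $\phi$ and possibly changing its sign, the induced data are synchronised with $\varsigma=1$. They still satisfy \eqref{data}, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{rem}
If $R[g_0]>0$, then \eqref{Fried} forces recollapse. The theorem then applies at both ends, and describes the whole maximal development of the perturbations.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:Kasner}]
For a non-tilted Bianchi~I solution we have $X=0$ and $v=0$. By \eqref{kappa}, the trace-free part of $\kappa$ is constant. We can write $\kappa=\ko+\vartheta\,\Id$, where $\ko$ is constant, $\tr\ko>0$ and $(\tr\ko)^2-|\ko|^2=\varsigma^2$. Then \eqref{Ham} and \eqref{kappa} become
\begin{equation*}
2n^2\rho=(d-1)\,\vartheta\,(2\tr\ko+\vartheta d),\qquad \pt\vartheta=-\tfrac{1-K}{d-1}\,n^2\rho,\qquad \vartheta>0 .
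\end{equation*}
Conversely, every such $\ko$ and every $\vartheta(0)>0$ give a solution. We see that $\vartheta$ and $n^2\rho$ tend to zero, so the limiting exponents are the eigenvalues of $\ko/\tr\ko$. If $\ko$ is admissible, then $E\to0$ by \eqref{nE}. Hence \eqref{data} holds strictly on a late slice, and we conclude as above. When $\phi\equiv0$, we keep that slice and its constant lapse for the perturbed solution.

For $d\geq10$, take three exponents equal to $(1-\sqrt{21})/10$, seven equal to $(7+3\sqrt{21})/70$, and the rest equal to zero; cf.~\cite{DHS}. Then $\sum q_I=\sum q_I^2=1$ and $-0.36<q_I<0.3$. So \eqref{subcrit} holds, and \eqref{fluidcond} holds for every $K\in(0,1)$.
\end{proof}

\subsection{The tilt instability}

\begin{proof}[Proof of Theorem \ref{thm:tilt}]
By Theorem \ref{thm:main}(ii), $q_\pm$ are as close to $1/d$ as we wish for small perturbations. Part (a) now follows from \eqref{tilt}. The vorticity $d(hu^\flat)$ annihilates $u$ and is transported by the flow. So the hypothesis in (b) implies that $dV\neq0$ on a dense subset of every slice. Part (b) follows from Theorem \ref{thm:main}(iv).

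For (c), let $\Sigma=(\mathbb R/2\pi\mathbb Z)^d$, with initial frame parallel to the coordinate axes. We keep $\bar g$, $n$ and $\varsigma$ of the FLRW data, and add to $\kappa$ the matrix
\begin{equation*}
\eta_1(\mathbf e_2\otimes\mathbf e_2-\mathbf e_1\otimes\mathbf e_1)+\eta_2\cos x^1\,(\mathbf e_1\otimes\mathbf e_2+\mathbf e_2\otimes\mathbf e_1),\qquad 0<\eta_2\ll\eta_1\ll1 .
\end{equation*}
The map $(\rho,v)\mapsto(T(e_0,e_0),T(e_0,e_I))$ is a local diffeomorphism near $v=0$. So the constraints \eqref{mom} and \eqref{Ham} determine $\rho$ and $v$ close to their FLRW values. The only non-zero component of $v$ is $v_2$, and it vanishes exactly on $\Sigma_0=\{\sin x^1=0\}$.

The data are invariant under translations in $x^2,\dots,x^d$ and under the maps
\begin{equation*}
(x^1,x^2)\mapsto(-x^1,-x^2),\qquad x^1\mapsto\pi-x^1,\qquad x^i\mapsto-x^i\quad(i\geq3).
\end{equation*}
By uniqueness the solution has the same symmetries. Each point of $\Sigma_0$ is fixed by a symmetry with spatial differential $-\Id$. Hence $v\equiv0$ and $\Gamma\equiv1$ on $\Sigma_0$, and $\Phi_\infty$ fixes $\Sigma_0$ pointwise. Since $\partial_2$ generates a symmetry, $V(\partial_2)$ is constant along flow lines. Therefore $V_\infty(\partial_2)\neq0$ on $\Sigma\setminus\Sigma_0$.

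On $\{x^1=\pi/2\}$ the reflections force $\bar g$ to be diagonal for all $\tau$. There $e_I$ stays parallel to $\partial_I$, and $\kappa$ is diagonal. As in the proof of \eqref{tilt}, we get $\Gamma^{1-K}\gtrsim n^{K-q_2}$ for large $\tau$, where $q_2=(\kappa_\infty)_{22}/\tr\kappa_\infty$.

For $\eta_2=0$ the trace-free part of $\kappa$ is constant, so $q_2>1/d$. By Cauchy stability and the uniform rate in Theorem \ref{thm:main}(ii), this inequality persists for small $\eta_2$. Thus $\Gamma\to\infty$ on $\{x^1=\pi/2\}$ for every $K\leq1/d$.

Finally, let $K<1/d$. From $\rho^{1/(1+K)}=e^\psi/(n\Gamma)$ we obtain
\begin{equation*}
\frac{\log\rho}{(1+K)\tau}=\tr\kappa_\infty-\frac{\log\Gamma}\tau+O(\tau^{-1}).
\end{equation*}
The term $\tau^{-1}\log\Gamma$ vanishes on $\Sigma_0$. At every other point, \eqref{tilt} shows that its lower limit is at least a fixed positive constant. The function $\tr\kappa_\infty$ is continuous. The mean value theorem therefore gives
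\begin{equation*}
\tau^{-1}\sup_O\frac{|\partial\rho|}\rho\longrightarrow\infty\qquad\text{as }\tau\to\infty
\end{equation*}
for every open set $O$ that meets $\Sigma_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B26} F.~Beyer, \emph{The extremely-tilted fluid regime near asymptotically Kasner big bang singularities}, arXiv:2602.19361.

\bibitem{BL17} F.~Beyer and P.~G.~LeFloch, \emph{Self-gravitating fluid flows with Gowdy symmetry near cosmological singularities}, Comm. Partial Differential Equations \textbf{42} (2017).

\bibitem{BMO} F.~Beyer, E.~Marshall and T.~A.~Oliynyk, \emph{Past instability of FLRW solutions of the Einstein-Euler-scalar field equations for linear equations of state $p=K\rho$ with $0\leq K<1/3$}, arXiv:2405.09095.

\bibitem{BO20} F.~Beyer and T.~A.~Oliynyk, \emph{Relativistic perfect fluids near Kasner singularities}, arXiv:2012.03435.

\bibitem{BO21} F.~Beyer and T.~A.~Oliynyk, \emph{Localized big bang stability for the Einstein-scalar field equations}, Arch. Ration. Mech. Anal. \textbf{248} (2024).

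\bibitem{BO23} F.~Beyer and T.~A.~Oliynyk, \emph{Past stability of FLRW solutions to the Einstein-Euler-scalar field equations and their big bang singularities}, arXiv:2308.07475.

\bibitem{BOZ} F.~Beyer, T.~A.~Oliynyk and W.~Zheng, \emph{Localized past stability of the subcritical Kasner-scalar field spacetimes}, preprint, 2025.

\bibitem{CB} Y.~Choquet-Bruhat, \emph{General relativity and the Einstein equations}, Oxford University Press, 2009.

\bibitem{CBR} Y.~Choquet-Bruhat and T.~Ruggeri, \emph{Hyperbolicity of the $3+1$ system of Einstein equations}, Comm. Math. Phys. \textbf{89} (1983), 269--275.

\bibitem{DHS} J.~Demaret, M.~Henneaux and P.~Spindel, \emph{Non-oscillatory behaviour in vacuum Kaluza-Klein cosmologies}, Phys. Lett. B \textbf{164} (1985), 27--30.

\bibitem{FOOW} D.~Fajman, M.~Ofner, T.~A.~Oliynyk and Z.~Wyatt, \emph{The stability of relativistic fluids in linearly expanding cosmologies}, Int. Math. Res. Not. IMRN (2024).

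\bibitem{FMO} G.~Fournodavlos, E.~Marshall and T.~A.~Oliynyk, \emph{Future stability of perfect fluids with extreme tilt and linear equation of state $p=c_s^2\rho$ for the Einstein-Euler system with positive cosmological constant: the range $\frac13<c_s^2<\frac37$}, preprint, 2024.

\bibitem{FRS} G.~Fournodavlos, I.~Rodnianski and J.~Speck, \emph{Stable big bang formation for Einstein's equations: the complete sub-critical regime}, J. Amer. Math. Soc. \textbf{36} (2023), 827--916.

\bibitem{FG} A.~Franco-Grisales, \emph{Localized formation of quiescent big bang singularities}, arXiv:2604.02104.

\bibitem{Li} A.~Lichnerowicz, \emph{Relativistic hydrodynamics and magnetohydrodynamics}, Benjamin, 1967.

\bibitem{Ol} T.~A.~Oliynyk, \emph{On the fractional density gradient blow-up conjecture of Rendall}, Comm. Math. Phys. \textbf{405} (2024).

\bibitem{OGPR} H.~Oude Groeniger, O.~Petersen and H.~Ringstr\"om, \emph{Formation of quiescent big bang singularities}, arXiv:2309.11370.

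\bibitem{Ri} H.~Ringstr\"om, \emph{The Cauchy problem in general relativity}, European Mathematical Society, 2009.

\bibitem{RS18} I.~Rodnianski and J.~Speck, \emph{Stable big bang formation in near-FLRW solutions to the Einstein-scalar field and Einstein-stiff fluid systems}, Selecta Math. (N.S.) \textbf{24} (2018), 4293--4459.

\bibitem{RS22} I.~Rodnianski and J.~Speck, \emph{On the nature of Hawking's incompleteness for the Einstein-vacuum equations: the regime of moderately spatially anisotropic initial data}, J. Eur. Math. Soc. \textbf{24} (2022), 167--263.

\bibitem{SU} P.~Sandin and C.~Uggla, \emph{Perfect fluids and generic spacelike singularities}, Classical Quantum Gravity \textbf{27} (2010), 025013.

\bibitem{Ta} M.~E.~Taylor, \emph{Partial differential equations III: Nonlinear equations}, Springer, 1996.

\bibitem{Zh} W.~Zheng, \emph{Localized big bang stability of spacetime dimensions $n\geq4$}, arXiv:2601.21677.

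\end{thebibliography}

\end{document}
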